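\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[The Falkenhagen law]{The Falkenhagen law for the viscosity of
dilute Brownian electrolytes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian ions of charges $\pm1$ in three dimensions, with
arbitrary friction coefficients and a Coulomb interaction regularized
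at a fixed ionic radius. The Bjerrum length is a sufficiently small
fixed fraction of this radius. We show that the ionic contribution to
the shear viscosity, defined by the Green--Kubo formula in the
thermodynamic limit, is finite at low concentration. We also prove that
it vanishes like the square root of the concentration, with the
coefficient predicted by Falkenhagen, Dole and Vernon in 1929--1932.
The proof uses two equilibrium results for the two-component Coulomb
gas: a Poincar\'e inequality which is uniform in the volume, and a form
of Debye screening which holds after conditioning on all the ions
outside a ball.
\end{abstract}

\maketitle

\section{Introduction}

The transport coefficients of an ionic solution are not smooth
functions of the concentration, because the range of the effective
interaction diverges on dilution. This paper concerns the shear
viscosity. We use the customary description in which the solvent enters
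only through its dielectric constant and through friction. The ions,
of charges $\pm1$, perform overdamped Brownian motions with friction
coefficients $\zeta_\pm$. Two ions at a large distance $r$ have energy
$\pm k_BT\ell_B/r$, where $\ell_B$ is the \emph{Bjerrum length}. At
total concentration $z$, the inverse \emph{Debye length} is
$\kappa=(4\pi\ell_Bz)^{1/2}$. A shear flow deforms the cloud of
opposite charge around each ion, and the resulting electrostatic stress
adds a term $\eta$ to the viscosity of the solvent.

Jones and Dole \cite{JD} observed in 1929 that $\eta$ is of order
$\sqrt z$. Falkenhagen and Dole \cite{FD} computed the coefficient for
equal frictions, and Falkenhagen and Vernon \cite{FV} for unequal ones.
With $\bar\zeta=(\zeta_++\zeta_-)/2$ and $\zeta'=(\zeta_+-\zeta_-)/2$,
their \emph{limiting law} is
\begin{equation}\label{law}
\eta\sim\kappa\,\mc I\quad\text{as }z\to0,\qquad
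\mc I:=\frac1{480\pi}\Big[\bar\zeta-4(3-2\sqrt2)\,
\frac{\zeta'^2}{\bar\zeta}\Big].
\end{equation}
Onsager and Fuoss \cite{OF} extended it to mixtures. It has since been
rederived from fluctuating hydrodynamics \cite{Wa,Ok,Ro}, and it is
the starting point of current theories of concentrated solutions
\cite{Ro,Ra}. All these derivations close a hierarchy of equations or
expand a stochastic field equation, with no control of the error.

The mathematical results on dilute electrolytes concern equilibrium.
Exponential clustering was proven in \cite{Br,BF,Im}, and the
Debye--H\"uckel limit of the pressure and of the correlation functions
in \cite{Ke}. We know of no proof of \eqref{law}, nor of the finiteness
of $\eta$ for a Coulomb gas. The obstacle is the order of the limits.
The Green--Kubo formula expresses $\eta$ as the time integral of the
stress correlation function, and volume and time have to be sent to
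infinity before $z\to0$. Unlike a diffusion coefficient \cite{Sp}, this
integral has no a priori upper bound; one expects it to be infinite in
a solid. Moreover the number of ions is conserved, so the dynamics has
arbitrarily slow modes. An error term of small variance could therefore
contribute an infinite amount.

We prove \eqref{law} with the limits in this order, and with a
polynomial error bound. The ions are soft, and $\ell_B$ is assumed
small compared with their radius. Both lengths are kept fixed as
$z\to0$.

The upper bound on $\eta$ is an application of Thomson's principle (see
\cite{Sh} for its use in particle systems). We have to write the stress
as the divergence of a \emph{flow}, a vector field on the configuration
space, whose energy is proportional to the volume. An explicit flow
accounts for the value $\kappa\mc I$ and leaves a small remainder. A
flow for the remainder is constructed in three steps.

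First, we allow ions to be created and destroyed. Spectral gaps for
birth and death processes have been obtained from Bochner identities in
\cite{BCDP,KKO}. The criterion of \cite{KKO} involves the Mayer
function of the pair potential, which for a Coulomb gas has a
nonintegrable term $r^{-2}$ of the wrong sign. We show that, for
symmetric rates, the Mayer function can be replaced by the hyperbolic
tangent of a quarter of the potential, in which this term is absent. An
estimate with a similar leading term was used for Ising spins in
\cite{Wg}.

Second, we localize the births. For short range interactions, spectral
gaps imply spatial mixing \cite{GJ}. Here we insert weakly conducting
shells, across which the Bochner identity gives decay by the method of
Combes and Thomas \cite{CT}. We then show that the shells have little
effect, since the ions already expel the field. The interpolation is of
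the kind used in cluster expansions \cite{GJS,BF}, but finitely many
shells suffice.

Third, we replace births by displacements. We decompose the remainder
into martingale differences, as is customary for nongradient systems
\cite{VY}, and solve a local birth and death problem for each of them.
A reflection symmetry shows that the resulting field of birth rates has
little weight at long wavelengths. In three dimensions it is then the
divergence of a square integrable current.

\section{The model}

This section introduces the units, the equilibrium measure and the
dynamics.

\subsection{The interaction}

Fix $\ell_B>0$ and an ionic radius $a_0>0$. Ions of charges $q,q'$ at
distance $r$ have energy $qq'\ell_B(1-e^{-r/a_0})/r$, in units of
$k_BT$. From now on $z$ is the total activity,
$\kappa:=(4\pi\ell_Bz)^{1/2}$, and lengths are measured in units of
$\kappa^{-1}$. The parameters become
\[
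n:=z\kappa^{-3},\qquad \beta:=1/n=4\pi\ell_B\kappa,\qquad
a:=\kappa a_0,\qquad \e_0:=\beta/a=4\pi\ell_B/a_0 .
\]
The dilute limit is $n\to\infty$ with $\e_0$ fixed.

\begin{assumption}
We assume throughout that $\e_0$ is smaller than a suitable absolute
constant, and that $n$ is large. In particular $a\le n^{-1/4}$.
\end{assumption}

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$ with $L$ large. We write $|x|$
for the distance from the origin, $B_r$ for the ball of radius $r$
around it, and $\int_k$ for $L^{-3}\sum_{k\in(2\pi/L)\mathbb Z^3}$.
To periodize the potential we damp it at the scale of the torus. Set
\begin{equation}\label{U}
\la k\ra^2:=|k|^2+L^{-2},\qquad A(k):=\la k\ra^2+a^2\la k\ra^4,\qquad
\hat U(k):=\beta/A(k).
\end{equation}
As $L\to\infty$, $U(x)$ converges to $\beta(1-e^{-|x|/a})/(4\pi|x|)$,
the above potential in the new units. We have $U(0)\le\e_0$ and
\begin{equation}\label{Ub}
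0\le U(x)\le \frac{C\beta}{a+|x|},\qquad
|\nabla^jU(x)|\le C_j\beta|x|^{-1-j}\quad\text{for }|x|\ge1 .
\end{equation}
Kernels and Fourier multipliers are identified with the corresponding
operators.

\subsection{Gibbs measure}

An ion is a pair $\xi=(x,q)\in\Lambda\times\{\pm1\}$, and $d\xi$ is the
product of Lebesgue measure and the uniform probability on $\{\pm1\}$.
A configuration $\om$ is a finite set of ions $\xi_j=(x_j,q_j)$. Its
\emph{charge}, \emph{number} and \emph{potential} fields are
\[
\rho:=\sum_jq_j\delta_{x_j},\qquad N:=\sum_j\delta_{x_j},\qquad
\vp:=U\rho .
\]
We write $\rho(f)=\int f\,d\rho$ and $\vp(\sigma)=\int\vp\,d\sigma$.
The Gibbs measure $\mu$ has density proportional to
$\exp\{-\sum_{i<j}q_iq_jU(x_i-x_j)\}$ with respect to the Poisson
process of intensity $n\,d\xi$. Its expectation $\E$ satisfies the
Georgii--Nguyen--Zessin identity
\begin{equation}\label{gnz}
\E\sum_jF(\xi_j,\om-\xi_j)=\E\int\lambda(\xi,\om)F(\xi,\om)\,d\xi,
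\qquad\lambda(\xi,\om):=ne^{-q\vp(x)} .
\end{equation}
We let $\vp_j$ be the potential at $x_j$ of the other ions, and
$\lambda_j:=ne^{-q_j\vp_j}$. Finally,
$D_\xi g(\om):=g(\om+\xi)-g(\om)$.

\subsection{Brownian dynamics}

Given $\zeta_\pm>0$, the ions move according to
\[
dx_j=-\zeta_{q_j}^{-1}\sum_{i\ne j}q_iq_j\nabla U(x_j-x_i)\,dt
+(2/\zeta_{q_j})^{1/2}\,dW_j .
\]
This process is reversible for $\mu$, with Dirichlet form
$\mc D(g):=\E\sum_j\zeta_{q_j}^{-1}|\nabla_jg|^2$. The \emph{shear
stress} is
\[
\Pi:=\sum_{i<j}q_iq_jP(x_i-x_j)=\tfrac12\la\rho,P\rho\ra,\qquad
\hat P:=-k_1\partial_{k_2}\hat U
=\frac{2\beta k_1k_2(1+2a^2\la k\ra^2)}{A^2},
\]
so that $P$ is the periodic version of $x_2\partial_1U$. The
Green--Kubo viscosity at Laplace frequency $\nu>0$ is
\begin{equation}\label{gk}
\eta_{L,\nu}:=\frac\kappa{L^3}\int_0^\infty e^{-\nu t}\,
\E[\Pi(0)\Pi(t)]\,dt
=\frac\kappa{L^3}\sup_g\big\{2\E[\Pi g]-\mc D(g)-\nu\E g^2\big\}.
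\end{equation}
The prefactor $\kappa$ restores the physical units.

\section{Main results}

\subsection{Poincar\'e inequality}

The first result says that the birth and death process with birth rate
$\lambda$ and unit death rate has a spectral gap, uniformly in $L$.

\begin{theorem}\label{tP}
For every $g\in L^2(\mu)$,
$\Var(g)\le2\,\E\int\lambda\,(D_\xi g)^2\,d\xi$. The same inequality
holds for the gas confined to a subset of $\Lambda$, in any bounded
external electric potential.
\end{theorem}

\subsection{Conditional screening}

The clustering proven in \cite{Br,BF,Im} concerns correlation functions
of a given order. We need instead a bound which is uniform over all
functions of the ions outside a ball.

\begin{theorem}\label{tS}
For each $K$ there is $C_K$, independent of $n$ and $L$, with the
following property. Let $1\le r\le L/4$, let $\sigma$ be a complex
measure on $B_{r/4}$ of total variation at most $2$, and let $G$ be a
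function of the ions outside $B_r$ with $|G|\le1$. Then
\[
\big|\Cov(e^{-\vp(\sigma)},G)\big|\le C_Kr^{-K}.
\]
\end{theorem}

\subsection{The limiting law}

Since $\eta_{L,\nu}$ is monotone in $\nu$, we can define the upper and
lower viscosities in the thermodynamic limit by
\[
\overline\eta:=\lim_{\nu\downarrow0}\limsup_{L\to\infty}\eta_{L,\nu},
\qquad
\underline\eta:=\lim_{\nu\downarrow0}\liminf_{L\to\infty}\eta_{L,\nu}.
\]

\begin{theorem}\label{tF}
Fix $\zeta_\pm>0$, and $\ell_B,a_0$ with $\ell_B/a_0$ smaller than an
absolute constant. There are $C,c>0$ such that, for all small $z$,
\[
\kappa\,\mc I\,(1-Cz^c)\le\underline\eta\le\overline\eta
\le\kappa\,\mc I\,(1+Cz^c),
\]
where $\mc I$ is the constant in \eqref{law}.
\end{theorem}

\begin{remark}
The concentration equals $z\,\E\cosh\vp(0)$, which is $z(1+O(z^c))$ by
\eqref{phi4} below. It can thus replace the activity in the theorem.
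Hard cores, unequal valences and hydrodynamic interactions are not
covered by our proof.
\end{remark}

\section{Equilibrium tools}

Here we prove Theorem \ref{tP} and derive the moment bounds used later.
We do so for a class of perturbations of $U$, which will be needed in
Section \ref{sS}.

\subsection{Additional notation}

We write $\|\cdot\|_p$ for $L^p$ norms of random variables, $|\cdot|_p$
for those of functions of space, and
$\|\sigma\|_V^2:=\la\bar\sigma,V\sigma\ra$. Unless we say otherwise,
constants (including those implicit in $\lesssim$) do not depend on
$n$, $L$ or the radius $r\ge1$ under consideration. An exponent denoted
by $C$ is also independent of $p$ and $K$.

A family of random variables $X$ is \emph{tame} if $\|X\|_p\le C_p$ for
all $p<\infty$, and \emph{polynomial} if $\|X\|_p\le C_p(nr)^C$ for all
$p<\infty$. For $y\ge(nr)^{-C}$ we write $X\prec y$ if $X$ is
polynomial and $\|X\|_2\le C_\e(nr)^\e y$ for all $\e>0$. By H\"older's
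inequality and interpolation, this relation is preserved when $X$ is
multiplied by a tame factor.

A kernel $V$ is \emph{admissible} if $V=\beta(A+T)^{-1}$, where $T$ is
an integral operator with bounded real kernel and
$0\le T\le\la k\ra$ as operators. Then $V$ is continuous and
$0\le V\le U$ as operators, so $|V(x,y)|\le\e_0$. We denote by
$V^{\circ j}$ the kernel $V(x,y)^j$ and set
$J(x,y):=\tanh(V(x,y)/4)$.

\begin{lemma}\label{lH}
There is an absolute constant $C_0$ such that, for admissible $V$,
\[
V^{\circ j}\le(C_0\e_0)^{j-1}V\quad(j\ge1),\qquad V/8\le J\le V
\]
as operators.
\end{lemma}

\begin{proof}
Take $a$ as unit of length, so that $U=\e_0u$ with
$\hat u=(\la k\ra^2+\la k\ra^4)^{-1}$. Splitting the convolution
according to which momentum is larger gives
$\hat u*\hat u\lesssim(\la k\ra+\la k\ra^4)^{-1}\lesssim\hat u$. By
induction, in the original units and for $j\ge2$,
\[
\widehat{U^j}\le\frac{(C\e_0)^{j-1}\beta}{\la k\ra/a+a^2\la k\ra^4}
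\le\frac{(C_0\e_0)^{j-1}\beta}{A+\la k\ra}.
\]
Schur's product theorem gives $V^{\circ j}\le U^{\circ j}$, while
$\beta(A+\la k\ra)^{-1}\le V$. This proves the first bound. The second
follows from the Taylor series of $\tanh$.
\end{proof}

\subsection{Sine-Gordon representation}

Let $\hat n:=ne^{U(0)/2}$ and let $\E_0$ refer to the Poisson process
of intensity $\hat n\,d\xi$. For admissible $V$, let $\mu_V$ have
density proportional to $e^{-\la\rho,V\rho\ra/2}$ with respect to this
process; thus $\mu_U=\mu$. When working with $\mu_V$ we put
$\vp=V\rho$. Then \eqref{gnz} holds with $\lambda=z(x)e^{-q\vp(x)}$,
where $z(x):=\hat ne^{-V(x,x)/2}\in[n,\hat n]$.

Let $\psi$ be the centered Gaussian field with covariance $U$. Let
$\la\cdot\ra_V$ be the expectation for its law reweighted by
$\exp\{\hat n\int\cos\psi-\la\psi,T\psi\ra/2\beta\}$. For a function
$G$ of $\om$ set
$\check G(\psi):=\E_0[Ge^{i\rho(\psi)}]/\E_0[e^{i\rho(\psi)}]$. The map
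$G\mapsto\check G$ is multiplicative on functions of disjoint regions.
Gaussian integration gives
\begin{equation}\label{sg}
\E[G\,\Psi_\sigma]=\la\check G\,e^{i\psi(\sigma)}\ra_V,\qquad
\Psi_\sigma:=e^{-\vp(\sigma)-\la\sigma,V\sigma\ra/2}.
\end{equation}
The following consequences are standard (see, e.g., \cite{FP}). For
real $\sigma$ and $g$, bounding the right-hand side by its supremum
yields
\begin{equation}\label{gd}
\E e^{\vp(\sigma)}\le e^{\|\sigma\|_U^2/2},\qquad
\E e^{\rho(g)}\le\exp\Big\{\hat n\int(\cosh g-1)\Big\}.
\end{equation}
Hence $\|\vp(\sigma)\|_p\lesssim\|\sigma\|_U$, the variables
$(\lambda/n)^{\pm1}$ are tame, and the $j$-point correlation functions
are at most $\hat n^j$.

For $a\le s\le L$ write $U=U^s+U_s$, where $U^s$ is defined by
\eqref{U} with $s$ in place of $a$. Under $\mu$, by \eqref{gd},
\begin{equation}\label{split}
\|U^s\rho(x)\|_p\lesssim(\beta/s)^{1/2},\qquad
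0\le U_s(x)\lesssim\beta e^{-|x|/s}/(a+|x|).
\end{equation}
For $s=n^{-1/4}$, the integrals $n\int U_s^j$ are $O(n^{-1/2})$,
$O(n^{-5/4})$, $O(n^{-2}\log n)$, $O(n^{-2})$ for $j=1,2,3,4$. The
bound on the correlation functions gives
$\E(U_s\rho(x))^4\lesssim n^{-2}$. Therefore
\begin{equation}\label{phi4}
\|\vp(x)\|_4\lesssim n^{-3/8},\qquad
\vp(x)^2e^{C|\vp(x)|}\prec n^{-3/4}.
\end{equation}

\subsection{A Bochner identity}

In this subsection $V$ is admissible and $\E$ refers to a Gibbs measure
with $\lambda=z(x)e^{-q(V\rho+h)(x)}$, for arbitrary bounded functions
$z\ge0$ and $h$. Put $b:=(z\lambda)^{1/2}$. Let $\mc C$ be the set of
square integrable functions which vanish when the number of ions is
large. To $f\in\mc C$ we associate the random measures
\[
\Gamma^0:=b\,D_\xi f\,d\xi,\qquad
\Gamma^1:=\sum_j\Big(\frac b\lambda D_{\xi}f\Big)(\xi_j,\om-\xi_j)\,
\delta_{\xi_j}.
\]
For functions $w,u$ on $\Lambda$ set
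\[
\mc G_wf:=\Gamma^0(w)-\Gamma^1(w),\qquad
\Gamma(u):=\Gamma^0(qu)+\Gamma^1(qu).
\]
Then $\mc G:=\mc G_1$ generates the process with birth rate $b$ and
death rate $b/\lambda$, and $\Gamma$ is a signed measure on $\Lambda$.
For a random function $H(x,\om)$ let $H^+:=H(x,\om+\xi)$. By
\eqref{gnz},
\begin{equation}\label{ibp}
\E[g\,\mc G_wf]=-\E\int wb\,D_\xi f\,D_\xi g\,d\xi,\qquad
\E\,\Gamma(H)=\E\int b\,D_\xi f\,q(H+H^+)\,d\xi .
\end{equation}

\begin{lemma}\label{lB}
Let primes denote evaluation at $\xi'=(x',q')$. For $f\in\mc C$ and
bounded $w_1,w_2$,
\begin{align}\label{boch}
\E[\mc G_{w_1}f\,\mc G_{w_2}f]={}&
\E\int w_1w_2\,z\,(1-J(x,x))(D_\xi f)^2\,d\xi
+\E\la w_1\Gamma,Jw_2\Gamma\ra\\
&+\E\iint w_1w_2'\,bb'\,(1-qq'J(x,x'))(D_\xi D_{\xi'}f)^2\,d\xi\,d\xi'.
\notag
\end{align}
Moreover, $\mc G\mc C$ is dense in the space of centered $L^2$
functions.
\end{lemma}

\begin{proof}
Put $d=D_\xi f$, $d'=D_{\xi'}f$, $d''=D_\xi D_{\xi'}f$ and
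$v=qq'V(x,x')$. Adding $\xi$ multiplies $b'$ by $e^{-v/2}$ and
$b'/\lambda'$ by $e^{v/2}$. By \eqref{gnz}, the diagonal part of
$\E\,\Gamma^1\otimes\Gamma^1$ has density $\E[zd^2]$. Off the diagonal,
the measures $\E[\Gamma^0\otimes\Gamma^0+\Gamma^1\otimes\Gamma^1]$ and
$\E[\Gamma^0\otimes\Gamma^1+\Gamma^1\otimes\Gamma^0]$ have densities
$\E[bb'Q_1]$ and $\E[bb'e^{-v/2}Q_2]$, where
\[
Q_1=dd'+(d+d'')(d'+d''),\qquad Q_2=d(d'+d'')+(d+d'')d' .
\]
Note that $Q_1-Q_2=d''^2$. The number $t=\tanh(v/4)=qq'J(x,x')$
satisfies $(1+t)e^{-v/2}=1-t$, whence
\[
Q_1-e^{-v/2}Q_2=(1-t)\,d''^2+t\,(Q_1+e^{-v/2}Q_2).
\]
Multiply by $w_1w_2'bb'$ and integrate. The left-hand side gives the
off-diagonal part of $\E[\mc G_{w_1}f\,\mc G_{w_2}f]$, and the last
term gives that of $\E\la w_1\Gamma,Jw_2\Gamma\ra$. Adding the diagonal
parts yields \eqref{boch}.

Let $G\in L^2$ be orthogonal to $\mc G\mc C$ and let
$\chi=(1-N(\Lambda)/m)_+$. Testing with $f=\chi^2G$ gives
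\[
\E\int b\,(D_\xi(\chi G))^2d\xi
=\E\int b\,G(\om)G(\om+\xi)(D_\xi\chi)^2d\xi
\le m^{-3/2}|z|_1^{1/2}\,\E G^2,
\]
by the Schwarz inequality and \eqref{gnz}. Letting $m\to\infty$ we get
$D_\xi G=0$, so $G$ is constant.
\end{proof}

Taking $w_1=w_2=1$ and using Lemma \ref{lH}, we obtain
\begin{equation}\label{coer}
\E\int z(D_\xi f)^2d\xi\le2\|\mc Gf\|_2^2,\qquad
\E\|\Gamma\|_V^2\le8\|\mc Gf\|_2^2 .
\end{equation}
By the density statement, $\Var(g)^{1/2}$ is the supremum of
$\E[g\,\mc Gf]$ over $\|\mc Gf\|_2\le1$. Combining \eqref{ibp},
\eqref{coer} and $b^2=z\lambda$, we find that for every random measure
$\sigma$, with $H=V\sigma$,
\begin{equation}\label{sP}
\Var(g)^{1/2}\le
\Big(2\,\E\int\lambda\,[D_\xi g-q(H+H^+)]^2d\xi\Big)^{1/2}
+\big(8\,\E\|\sigma\|_V^2\big)^{1/2}.
\end{equation}
The choice $\sigma=0$ proves Theorem \ref{tP}.

\subsection{Moment bounds}

In the next lemma the measure is $\mu_V$, the function $g$ has finite
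moments, and bounds in $L^p$ are meant for every $p<\infty$.

\begin{lemma}\label{lM}
\textup{(i)} If $\|D_\xi g\|_p\le C_p\tau(\xi)$, then
$\|g-\E g\|_p\lesssim\sqrt n\,|\tau|_2+|\tau|_\infty$.

\textup{(ii)} If $g=\sum_jf(\xi_j)$, then
$\E[\lambda(\xi)(g-\E g)^2]\lesssim n^2|f|_2^2$ for every $\xi$.

\textup{(iii)} Let $g$ be a centered smooth function of $\vp$, let the
measure $\dot g$ be its derivative, and put
$g_j(y):=\sup_{|t|\le1}|\partial_t^jg(\vp+tV(\cdot,y))|$. Suppose that
$\|\dot g\|_V$ is tame and $\|g_j(y)\|_p\le C_p\tau_j(y)$, where
\[
\tau_1\lesssim1,\qquad
n\int(\tau_1^3+\tau_1\tau_2+\tau_3)^2\,dy\lesssim1 .
\]
Then $g$ is tame.
\end{lemma}

\begin{proof}
For (i), normalize so that $\E g=0$ and
$\sqrt n|\tau|_2+|\tau|_\infty=1$. Apply \eqref{sP} with $\sigma=0$ to
$g^m$. Since $|D_\xi g^m|\le m|D_\xi g|(|g|+|D_\xi g|)^{m-1}$,
H\"older's inequality gives
\begin{equation}\label{ind}
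\|g\|_{2m}^{2m}\le(\E g^m)^2+C_m\big(1+\|g\|_{2m}^{2m-2}\big).
\end{equation}
Induction over $m=1,2,4,\dots$ proves the claim.

For (iii), apply \eqref{sP} to $g^m$ with
$\sigma=\frac m2g^{m-1}\dot g$. The bracket in \eqref{sP} is the error
of the trapezoidal rule for $t\mapsto g^m(\vp+tV(\cdot,x))$. It is thus
at most $C_m(1+|g|+g_1)^{m-1}(g_1^3+g_1g_2+g_3)$, and \eqref{ind}
follows again.

For (ii), the probability proportional to $\lambda(\xi)\mu_V$ is a
Gibbs measure in an external potential. By \eqref{sP}, the variance of
$g$ is $O(n|f|_2^2)$ both for this measure and for $\mu_V$. The two
means differ by $\Cov(g,\lambda)/\E\lambda=O(\sqrt n|f|_2)$.
\end{proof}

\section{Conditional screening}\label{sS}

This section is devoted to Theorem \ref{tS}. Fix an integer $M$, on
which constants may depend. We may assume that $G$ is real and $r$ is
large. Set $\delta:=1/100$ and $m:=r^{\delta-1}$. Let $S_1,\dots,S_M$
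be concentric shells in $B_r\setminus B_{r/2}$ whose thicknesses,
mutual distances and distances from the two boundary spheres are all at
least $r/(4M+2)$. Let $f_y$ be the uniform probability density on the
ball of radius $1/m$ around $y$. For $t\in[0,1]^M$ define
\[
\la u,T_iu\ra:=m^2\int_{S_i}u(f_y)^2\,dy,\qquad
T:=\sum_it_iT_i,\qquad V:=\beta(A+T)^{-1}.
\]
By the inequalities of Jensen, H\"older and Sobolev,
$T\le m^2\mathbf 1_{B_r}\le Cm^2r\la k\ra$. Hence $V$ is admissible.
From $0\le U-V\le\beta^{-1}UTU$ and \eqref{Ub} we get
$(U-V)(y,y)\lesssim\beta m^2r^3(r+|y|)^{-2}$. The Schwarz inequality
for this positive kernel then gives
\begin{equation}\label{Vb}
|V(x,y)|\lesssim\beta r^{2\delta}/(a+|x-y|)\qquad\text{for }x\in B_r .
\end{equation}
Let $\Phi(t)$ be the covariance of $\Psi_\sigma$ and $G$ under $\mu_V$.
We show that $\Phi$ is small as soon as one shell is present, and that
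its mixed derivative is small everywhere.

\subsection*{Decay across a shell}

\begin{lemma}\label{lA}
If $t_i=1$ for some $i$, then $|\Phi(t)|\lesssim e^{-cr^\delta}$.
\end{lemma}

\begin{proof}
Choose a smooth radial function $\vartheta$ which is zero near the
origin, varies only in the middle third of $S_i$, and equals
$-cr^\delta$ further out. For $c$ small we can require
$|\nabla\vartheta|+|\nabla^2\vartheta|\le c_1m$, with $c_1$ a small
constant. Let $\mc Q(u,v)=\la u,(A+T)v\ra$ and
$\mc Q(u)=\mc Q(u,u)$. The $L^2$ distance between $u$ and
$y\mapsto u(f_y)$ is $O(|\nabla u|_2/m)$, so
$m^2\int_{S_i}u^2\lesssim\mc Q(u)$.

Every term of $\mc Q(e^\vartheta u,e^{-\vartheta}v)-\mc Q(u,v)$ is
localized in $S_i$. Those coming from $A$ contain a derivative of
$\vartheta$. Those coming from $T$ are
$O(c_1m^2|u\mathbf 1_{S_i}|_2|v\mathbf 1_{S_i}|_2)$, because
$\vartheta$ varies by $O(c_1)$ on the support of $f_y$. For small $c_1$
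the difference is therefore at most
$\frac14\mc Q(u)^{1/2}\mc Q(v)^{1/2}$. Inverting,
\begin{equation}\label{ct}
e^\vartheta Ve^{-\vartheta}=V^{1/2}(1+E)V^{1/2},\qquad\|E\|\le1/3 .
\end{equation}

By Mercer's theorem $V(x,y)=\sum_le_l(x)e_l(y)$. For a multi-index
$\mathbf l$ of length $j-1$, let $e_{\mathbf l}$ be the corresponding
product. For any measure $\gamma$ we have
$\sum_{\mathbf l}\|e_{\mathbf l}\gamma\|_V^2
=\la\gamma,V^{\circ j}\gamma\ra$. Thus \eqref{ct} and Lemma \ref{lH}
give
$|\la\gamma,e^\vartheta V^{\circ j}e^{-\vartheta}\gamma\ra|
\le\frac43(C_0\e_0)^{j-1}\|\gamma\|_V^2$, and hence
\begin{equation}\label{wJ}
\la\gamma,e^\vartheta Je^{-\vartheta}\gamma\ra\ge\|\gamma\|_V^2/8 .
\end{equation}

Take $f_l\in\mc C$ with $\mc Gf_l\to G-\E G$, and let $\Gamma_l$ be the
associated measures. Put $w=e^{2\vartheta}$. By \eqref{boch},
$\mc G_wf_l$ is bounded in $L^2$ as $l\to\infty$. Since $D_\xi G=0$ in
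$B_r$, \eqref{ibp} gives
$\E[G\,\mc G_wf_l]=e^{-2cr^\delta}\E[G\,\mc Gf_l]$. We now use
\eqref{boch} with $w_1=w$, $w_2=1$, together with \eqref{wJ}, and get
\begin{equation}\label{small}
\limsup_l\E\|e^\vartheta\Gamma_l\|_V^2
\le8\lim_l\E[\mc G_wf_l\,\mc Gf_l]\le8e^{-2cr^\delta}.
\end{equation}

With $u=V\sigma$ we have
$D_\xi\Psi_\sigma=-q\tanh(u(x)/2)(\Psi_\sigma+\Psi_\sigma^+)$. By
\eqref{ibp},
\[
\Phi(t)=\lim_l\E[\Psi_\sigma\,\Gamma_l(\tanh(u/2))].
\]
Write $u^{j-1}=\sum c_{\mathbf l}e_{\mathbf l}$, where
$\sum|c_{\mathbf l}|^2=\|\sigma\|_V^{2j-2}$. Since $\vartheta=0$ on the
support of $\sigma$, \eqref{ct} and Lemma \ref{lH} yield
\[
|\Gamma(u^j)|=\Big|\sum_{\mathbf l}c_{\mathbf l}
\la\sigma,e^\vartheta Ve^{-\vartheta}(e_{\mathbf l}e^\vartheta\Gamma)\ra
\Big|\le\tfrac43\|\sigma\|_V^j\,\|e^\vartheta\Gamma\|_V .
\]
As $\|\sigma\|_V^2\le4\e_0$, we can sum the series of $\tanh$. The
claim follows from \eqref{small} and $\|\Psi_\sigma\|_2\lesssim1$.
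\end{proof}

\subsection*{The effect of the shells}

We first show that, on average, the potential can be replaced by a
multiple of its hyperbolic sine. Under $\mu_V$ define
\[
\Upsilon(x):=\frac{\sinh\vp(x)}{\E\cosh\vp(x)}-\vp(x),\qquad
\Upsilon'(x):=\frac{\cosh\vp(x)}{\E\cosh\vp(x)}-1 .
\]
Both are centered, the first one by charge symmetry.

\begin{lemma}\label{lU}
If $|f|\le r^{-3}\mathbf 1_{B_r}$, then for every $p<\infty$
\[
\Big\|\int f\Upsilon'\Big\|_p\lesssim r^{-1/3},\qquad
\Big\|\int f\Upsilon\Big\|_p\lesssim\sqrt\beta\,r^{-3/5}.
\]
\end{lemma}

\begin{proof}
By \eqref{Vb}, for $j=1,2,3$,
\[
I_j(y):=\int|f(x)||V(x,y)|^jdx\lesssim\beta r^{7\delta}(r+|y|)^{-j}.
\]
For $g=r^{1/3}\int f\Upsilon'$, the variable $\|\dot g\|_V^2$ is
$O(\beta r^{2/3+7\delta-1})$ in $L^p$. Lemma \ref{lM}(iii) applies with
$\tau_j=r^{1/3}I_j$ and gives the first bound. We deduce that
\begin{equation}\label{fV}
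\Big\|\int f(x)V(x,y)\Upsilon'(x)\,dx\Big\|_p
\lesssim\frac{\beta r^{-1/5}}{r+|y|}.
\end{equation}
Indeed, the region $|x-y|\le r^{8/9}$ contributes
$O(\beta r^{2\delta-11/9})$, and only if $|y|\le2r$. On its complement
$|V|\lesssim\beta r^{2\delta+1/9}/(r+|y|)$, and the first bound
applies.

Now let $g=\beta^{-1/2}r^{3/5}\int f\Upsilon$. By \eqref{fV},
$\|\dot g\|_V$ is tame, and we can take
$\tau_1=\sqrt\beta\,r^{2/5}/(r+|y|)$. For $j=2,3$ we take
$\tau_j=\beta^{-1/2}r^{3/5}I_j$. These functions satisfy the conditions
of Lemma \ref{lM}(iii).
\end{proof}

\begin{lemma}\label{lD}
For all $t\in[0,1]^M$,
$|\partial_{t_1}\cdots\partial_{t_M}\Phi(t)|\lesssim r^{-3M/100}$.
\end{lemma}

\begin{proof}
In \eqref{sg}, the derivative in $t_i$ inserts the factor
$-\frac{m^2}{2\beta}\int_{S_i}\psi(f_y)^2dy$ in the numerator or in the
normalization. Note that $m^2|S_i|\lesssim r^{1+2\delta}$, and set
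$\epsilon^2:=\beta r^{3\delta-1}$. It suffices to prove that, for
$I\subset\{1,\dots,M\}$ and $f_i=f_{y_i}$ with $y_i\in S_i$,
\begin{equation}\label{mom}
\Big|\Big\la\check Ge^{i\psi(\sigma)}\prod_{i\in I}\psi(f_i)^2
\Big\ra_V\Big|\lesssim\big(\epsilon^2r^{2\delta-1/10}\big)^{|I|}.
\end{equation}
Here the cases $G=1$ and $\sigma=0$ are included.

Let $\bar n(x)=z(x)\E\cosh\vp(x)\ge n$. In each shell, write one of the
two factors as
\[
i\psi(f_i)=\int f_i\Big(i\psi-i\frac{\hat n}{\bar n}\sin\psi\Big)
+i\hat n\int\frac{f_i}{\bar n}\sin\psi .
\]
The last term is the transform of $\rho(f_i/\bar n)$ under
$G\mapsto\check G$. Since the supports are disjoint, it can be absorbed
in $G$. By Lemma \ref{lM}(i),
$\|\rho(f_i/\bar n)\|_p\lesssim\epsilon/r$.

The other factors are converted by \eqref{sg}. Taken one at a time,
they become $\Psi_\sigma$, $-\vp(f_i)$ and $\int f_i\Upsilon$. Since
$\Psi_{\sigma+\sigma'}=\Psi_\sigma\Psi_{\sigma'}
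e^{-\la\sigma,V\sigma'\ra}$, their product becomes a sum over loopless
multigraphs with these factors as vertices. An edge differentiates its
two endpoints with respect to $\vp$ and joins them by $-V$. A family of
$l$ parallel edges has weight $1/l!$.

An edge either joins points at distance of order $r$, or has one end
averaged against some $f_i$. By \eqref{Vb} it is $O(\epsilon^2)$, and
we assign a factor $\epsilon$ to each of its ends. The vertex
$\Psi_\sigma$ is tame. A vertex $\vp(f_i)$ has degree at most one. It
contributes $O(\epsilon)$ in either case, because
$\|f_i\|_U\lesssim\epsilon$. For the vertices $\int f_i\Upsilon$ we
recall that $f_i\lesssim r^{3\delta-3}$ and distinguish three cases.
\begin{itemize}
\item Degree zero. By Lemma \ref{lU}, the $L^p$ norm is
$O(\epsilon r^{2\delta-1/10})$.
\item Degree $d\ge2$. The derivatives of $\Upsilon$ are bounded by
$e^{|\vp|}$, so the vertex contributes $O((C\epsilon)^d)$. Here
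$\epsilon\le r^{-1/3}$.
\item Degree one. Once the other end of the edge is fixed, we have an
average of $\Upsilon'$ with a deterministic weight. By Lemma \ref{lU}
it contributes $O(\epsilon r^{3\delta-1/3})$. If two such vertices are
joined to each other, we use this for one of them and the trivial bound
$O(\epsilon)$ for the other.
\end{itemize}
We fix the positions of the vertices estimated trivially, apply
H\"older's inequality, and then integrate over those positions. Each
shell contributes $O(\epsilon^2r^{2\delta-1/10})$, and the sum over
graphs converges. This proves \eqref{mom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tS}]
The integral of $\partial_{t_1}\cdots\partial_{t_M}\Phi$ over $[0,1]^M$
is the alternating sum of the values of $\Phi$ at the corners. Lemmas
\ref{lA} and \ref{lD} give $|\Phi(0)|\lesssim r^{-3M/100}$, and $M$ is
arbitrary.
\end{proof}

\section{Decomposition of the stress}

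We now construct the explicit flow, compute its energy, and estimate
the part of the stress which it does not account for. From here on the
measure is $\mu$. A function is called \emph{odd} if it changes sign
under reflection of the first coordinate of $\Lambda$. Odd random
variables are centered, and odd kernels have zero integral and vanish
at the origin.

\subsection*{The explicit flow}

Let $\Theta:=n^{\delta_1}$, with $\delta_1>0$ small. Let $\chi$ be a
smooth radial function with values in $[0,1]$, equal to one on $B_1$
and supported in $B_2$. With $s(k):=1+1/A(k)$, define
\[
\hat\alpha_0:=\chi(k/\Theta)\frac{\hat P}{2s},\qquad
\hat\alpha_1:=\frac{\zeta'}{\bar\zeta}\,\frac{\hat\alpha_0}{1+s},\qquad
X_q:=(q\alpha_0-s\alpha_1)\rho+q\alpha_1N,\qquad
v_q:=\nabla(-\Delta)^{-1}X_q .
\]
All these symbols are $O(\beta/(1+|k|^2))$ before the application of
$\nabla(-\Delta)^{-1}$. We can write $X_q=u_q\vp+q\alpha_1N$. The
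symbols of $u_q$ and $n\alpha_1$ contain the factor $k_1k_2$, and their
only denominators are $A+1$ and $2A+1$. Hence the kernels are odd, and
\begin{equation}\label{ker}
|\nabla^ju_q(x)|+n|\nabla^j\alpha_1(x)|
\le C_{j,K}\Theta^{3+j}(1+|x|)^{-K}.
\end{equation}

The flow assigns to the ion $j$ the velocity
$e^{q_j\vp_j}v_{q_j}(x_j)$. As in the classical lower bound on the
diffusivity in a potential, the exponential cancels the Boltzmann
factor. By \eqref{gnz} and integration by parts,
\begin{equation}\label{flow}
\E\sum_je^{q_j\vp_j}v_{q_j}(x_j)\cdot\nabla_jg
=\E\Big[g\sum_je^{q_j\vp_j}X_{q_j}(x_j)\Big].
\end{equation}

\begin{lemma}\label{lE}
For $t\in\{-1,0,1\}$ and $L$ large enough, depending on $n$,
\[
\frac n2\sum_q\zeta_q\,\E\big[e^{tq\vp(0)}|v_q(0)|^2\big]
=\mc I+O(n^{-c}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lM}(i), $\sqrt n\,v_q(0)$ is tame. In view of
\eqref{phi4} we may take $t=0$. For a stationary field $Z$ let
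$S_Z(k)=L^{-3}\E|\hat Z(k)|^2$, $k\ne0$. Let
$\bar n=n\E\cosh\vp(0)$. Applying \eqref{gnz} to
$\E[\rho(f)\rho(f')]$ and to $\E[N(f)N(f')]$ gives
\[
|sS_\rho-\bar n|\le n(S_{Z_1}S_\rho)^{1/2},\qquad
|S_N-\bar n|\le n(S_{Z_2}S_N)^{1/2},
\]
where $Z_1=\sinh\vp-\vp$ and $Z_2=\cosh\vp-1$. Consequently
\[
\big|S_\rho^{1/2}-(\bar n/s)^{1/2}\big|\le nS_{Z_1}^{1/2}/s,\qquad
\big|S_N^{1/2}-\bar n^{1/2}\big|\le nS_{Z_2}^{1/2}.
\]
By \eqref{phi4}, $\int_kS_{Z_i}\lesssim n^{-4/3}$. Both
$\hat\alpha_0/(s|k|)$ and $\hat\alpha_1/|k|$ are $O(\beta)$. We can
therefore replace $S_\rho$ by $n/s$ and $S_N$ by $n$, with an error
$O(n^{-c})$. The fields $\rho$ and $N$ are uncorrelated by charge
symmetry, so we are left with
\[
\frac{n^2}2\sum_q\zeta_q\int_k\frac1{|k|^2}
\Big[\frac{(q\hat\alpha_0-s\hat\alpha_1)^2}s+\hat\alpha_1^2\Big]
=\int_k\frac{n^2\hat\alpha_0^2}{|k|^2}
\Big[\frac{\bar\zeta}s-\frac{\zeta'^2}{\bar\zeta(1+s)}\Big].
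\]
Let $L\to\infty$. Removing $a$ and $\Theta$ costs $O(n^{-c})$, and the
spherical average of $k_1^2k_2^2/|k|^4$ is $1/15$. The result is
\[
\frac1{30\pi^2}\int_0^\infty\frac{k^2}{(k^2+1)^2}
\Big[\frac{\bar\zeta}{k^2+1}
-\frac{\zeta'^2}{\bar\zeta(2k^2+1)}\Big]dk
=\frac1{30\pi^2}\Big[\frac{\pi\bar\zeta}{16}
-\frac{\pi(3-2\sqrt2)\zeta'^2}{4\bar\zeta}\Big]=\mc I.\qedhere
\]
\end{proof}

\subsection*{The remainder}

Since $\rho+n\vp=s\rho$,
\[
\sum_jX_{q_j}(x_j)+n\int q\vp X_q\,d\xi
=\la s\rho,\alpha_0\rho+\alpha_1N\ra-\la N,s\alpha_1\rho\ra
=\la\rho,s\alpha_0\rho\ra .
\]
Let $\hat P_>:=(1-\chi(k/\Theta))\hat P$. Then
$|P_>(x)|\le C_K(1+|x|)^{-K}$ and $|P_>|_2^2\lesssim\beta^2/\Theta$.
Fix a smooth radial probability density $\theta$ on $B_1$ and set
\begin{equation}\label{R}
R:=\tfrac12\rho(\theta P_>\rho)
-\sum_j\theta(x_j)(e^{q_j\vp_j}-1)X_{q_j}(x_j)
+n\int\theta q\vp X_q\,d\xi .
\end{equation}
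Denoting translation by a subscript, we have
\begin{equation}\label{dec}
\Pi=\sum_je^{q_j\vp_j}X_{q_j}(x_j)+\int_\Lambda R_x\,dx .
\end{equation}

For $16\le r\le L/4$, let $R^r$ be obtained from $R$ by multiplying the
kernels $P_>$, $u_q$ and $\alpha_1$ by $\chi(16x/r)$. It is odd, and it
depends only on the ions and the potential in $B_{r/4}$. We write
$R^r[g]$ for the same expression with $\vp+g$ in place of $\vp$.

\begin{lemma}\label{lR}
If $\delta_1$ is small, then $R^r[g]\prec n^{-c}$, uniformly over
deterministic complex $g$ with $|g|_\infty\le n^{-1/2}$.
\end{lemma}

\begin{proof}
The polynomial bounds are clear from \eqref{gd}. By \eqref{gd}, Lemma
\ref{lM}(i), \eqref{ker} and Sobolev embedding, the $C^5(B_2)$ norm of
$X_q$ is $n^{-1/2}\Theta^C$ times a tame variable. Also $N(\theta)/n$
is tame.

The first term of \eqref{R} is centered, and $D_\xi$ maps it to a
centered linear statistic. By Theorem \ref{tP} and Lemma \ref{lM}(ii),
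its variance is $O(n^2|P_>|_2^2)=O(1/\Theta)$.

In the second term we linearize the exponential. By the Schwarz
inequality in $j$, \eqref{gnz} and \eqref{phi4}, the error is
$\prec\Theta^C(n\cdot n^{-3/2})^{1/2}=\Theta^Cn^{-1/4}$. There remains
\[
\sum_j\theta(x_j)q_j(\vp_j+g(x_j))X_{q_j}(x_j)
-n\int\theta q(\vp+g)X_q\,d\xi .
\]
Split $U=U'+U''$ with $\hat U'=\chi(k/\Theta')\hat U$. Since
$|U''|_2^2\lesssim\beta^2/\Theta'$, the Schwarz inequality and Lemma
\ref{lM}(ii) show that $U''$ contributes
$\prec\Theta^C\Theta'^{-1/2}$.

The $C^5(B_2)$ norm of $U'\rho$ is $n^{-1/2}\Theta'^C$ times a tame
variable. The self-interaction $U'(0)\lesssim\beta\Theta'$ can be
restored at a cost $\prec n^{-1/2}\Theta^C\Theta'$. We cut off $X_q$
and $X_qU'\rho$ smoothly outside $B_1$ and expand them in Fourier
series. For deterministic $|f|\le\theta$, Lemma \ref{lM}(i) and
\eqref{phi4} give $\|\sum_jf(\xi_j)-n\int f\,d\xi\|_4\lesssim\sqrt n$.
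So $U'$ and $g$ contribute $\prec n^{-1/2}(\Theta\Theta')^C$. We
conclude by taking $\Theta'$ to be a large power of $\Theta$, and then
$\delta_1$ small.
\end{proof}

Let $M^r$ be the conditional expectation of $R^r$ given the ions
outside $B_r$.

\begin{lemma}\label{lT}
For every $K$, $\|R-R^r\|_2+\|M^r\|_2\le C_Kn^Cr^{-K}$.
\end{lemma}

\begin{proof}
The first bound follows from the decay of the kernels. Let $G$ be as in
Theorem \ref{tS}. In $\E[GR^r]$ we remove the sums over ions by
\eqref{gnz}, which does not affect $G$. We then write each factor
$\vp(x)$ as a Cauchy integral of $e^{t\vp(x)}$ over $|t|=1$. This
expresses $\E[GR^r]$ as an integral of $\E[Ge^{-\vp(\sigma)}]$, with
$\sigma$ as in Theorem \ref{tS}, against a complex measure of mass
$O((nr)^C)$ which does not depend on $G$. Since $\E R^r=0$, we get
$\|M^r\|_1\le C_K(nr)^Cr^{-K}$. It remains to interpolate with the
polynomial bound in $L^4$.
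\end{proof}

\section{The viscosity}

The main step towards Theorem \ref{tF} is the following bound on the
remainder in \eqref{dec}.

\begin{proposition}\label{pR}
For every $g$ in the domain of $\mc D$,
\[
\Big|\E\Big[g\int_\Lambda R_x\,dx\Big]\Big|
\le L^{3/2}\big(Cn^{-c}\,\mc D(g)^{1/2}+o(1)\,\|g\|_2\big),
\]
where $o(1)\to0$ as $L\to\infty$ at fixed $n$, uniformly in $g$.
\end{proposition}

Fix a small $\delta_2>0$ and let $r_0:=n^{\delta_2}$. In this section
$r$ ranges over the numbers $2^ir_0\le L^{\delta_2}$, the largest of
which is $r_*$. Set
\[
F^{r_0}:=R^{r_0}-M^{r_0},\qquad
F^r:=(R^r-M^r)-(R^{r/2}-M^{r/2})\quad\text{for }r>r_0 .
\]
By Lemma \ref{lT}, $\|R-\sum_rF^r\|_2\le C_Kn^Cr_*^{-K}$. This is
smaller than any power of $L$, so we may replace $R$ by $\sum_rF^r$.

\subsection*{Local birth rates}

Fix $r$ and write $B=B_r$, $F=F^r$. Given the ions outside $B$, those
inside are distributed according to the Gibbs measure $\mu^h$ in $B$,
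where $h$ is the potential of the exterior ions. We regard $F$ as a
function of the ions in $B$ and of $h$. The formulas which define it
make sense for every bounded $h$, and they give $\mu^h(F)=0$.

By Theorem \ref{tP}, the Markov semigroup associated with the form
$\mu^h(\int_B\lambda(D_\xi u)^2d\xi)$ has a spectral gap at least
$1/2$. By interpolation, its generator has a bounded inverse on the
centered functions in $L^p(\mu^h)$, $2\le p<\infty$, uniformly in $h$.
Let $f$ be the centered solution of
\begin{equation}\label{weak}
\mu^h\Big(\int_B\lambda\,D_\xi f\,D_\xi u\,d\xi\Big)=\mu^h(Fu)
\qquad\text{for all }u\in L^2(\mu^h).
\end{equation}
Define the \emph{birth rate} $\mathfrak b(\xi):=\lambda D_\xi f$ for
$x\in B$ and, for a given charge $q$, the total birth rate
$Y:=\int_B\mathfrak b(x,q)\,dx$. By uniqueness in \eqref{weak}, $Y$ is
odd. Functions of $\xi$ are regarded as random variables by taking
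$\xi$ uniform. The argument $[g]$ indicates that $h$ is replaced by
$h+g$, and $\partial$ denotes differentiation in $g$.

\begin{lemma}\label{lL}
Let $\gamma:=n^{-1/2}r^{-3/2}$. For $j\le5$ and deterministic real
functions $g,g_1,\dots,g_j$ bounded by $\gamma$ on $B$,
\[
\mathfrak b\prec n^{1/2-c}r^C,\qquad
\partial^jY[g](g_1,\dots,g_j)\prec n^{1/2-c}r^C .
\]
If $r>r_0$, then $\|\mathfrak b\|_p+\|Y\|_p\le C_{p,K}n^Cr^{-K}$ for
all $p$ and $K$.
\end{lemma}

\begin{proof}
By \eqref{gd}, $\exp|\rho(g\mathbf 1_B)|$ is tame. So are the density
of $\mu^{h+g}$ with respect to $\mu^h$ and its inverse. The relation
$\prec$ is therefore unaffected if the conditional law $\mu^h$ is
replaced by $\mu^{h+g}$.

Lemma \ref{lR} and Cauchy's formula give
$\partial^jR^r[g]\prec n^{-c}$. Since
\[
M^r[g]=\mu^h\big(R^r[g]e^{-\rho(g\mathbf 1_B)}\big)\big/
\mu^h\big(e^{-\rho(g\mathbf 1_B)}\big),
\]
the same holds for $M^r$, and hence for $F$. The generators for $h+g$
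and for $h$ differ by $\int_B\lambda(e^{-qg}-1)D_\xi\,d\xi$. By
\eqref{gnz} this operator, as well as its derivatives in $g$, maps
$L^{2p}$ to $L^p$ and preserves polynomial families. The resolvent
identity shows that $f[g]$, modulo constants, is smooth in $g$ with
values in every $L^p$, and that its derivatives are polynomial.

To get the sharp bound, write \eqref{weak} for $h+g$ as
\[
\mu^h\Big(\int_B\lambda e^{-\rho(g\mathbf 1_B)-qg(x)}
D_\xi f[g]\,D_\xi u\,d\xi\Big)
=\mu^h\big(e^{-\rho(g\mathbf 1_B)}F[g]u\big).
\]
Differentiate $j$ times and then take for $u$ the centered version of
$\partial^jf[g]$. One term is the Dirichlet form of $u$. The others
pair $u$ with $\partial^iF$, or $D_\xi u$ with $D_\xi\partial^if$ for
some $i<j$, with tame weights. By Theorem \ref{tP} and induction,
\[
\Big(\int_B\lambda\,(D_\xi\partial^jf[g])^2\,d\xi\Big)^{1/2}
\prec n^{-c}.
\]
The first two claims follow by the Schwarz inequality. For $r>r_0$,
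Lemma \ref{lT} gives
$\E\int_B\lambda(D_\xi f)^2d\xi\le2\|F\|_2^2\le C_Kn^Cr^{-K}$, and we
interpolate with the polynomial bounds.
\end{proof}

\subsection*{Long wavelengths}

The variable $Y$ depends on distant ions through $h$, so its translates
have no evident decorrelation. Let $Y^j$ be its $j$th derivative in the
direction of the constant function $\gamma$. Each $Y^j$ is odd. Let
$\Sigma_j(\ell)$ be the mass which the spectral measure of the
stationary field $(Y^j_x)_{x\in\Lambda}$ gives to $\{|k|\le1/\ell\}$.
Below, $\Xi$ denotes a quantity of the form $Cn^{1/2-c}r^C$.

\begin{lemma}\label{lS}
For $1\le\ell\le L$, $\Sigma_1(\ell)\le\Xi^2\ell^{-2}$ and
$\Sigma_0(\ell)\le\Xi^2\ell^{-3}\log^2(2\ell)$.
\end{lemma}

\begin{proof}
Fix $j\le2$ and let $p$ be the heat kernel on $\Lambda$ at time
$\ell^2$. The centered variable $Z=\int p(x)Y^j_x\,dx$ satisfies
$\Sigma_j(\ell)\lesssim\Var(Z)$. We bound $\E[Z\,\mc Gf]$ for
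$f\in\mc C$ with $\|\mc Gf\|_2\le1$. Put $w=\chi(\cdot/r^2)$ and
$w_x=w(\cdot-x)$. In the term containing $Y^j_x$ we split
$\mc G=\mc G_{w_x}+\mc G_{1-w_x}$.

\emph{Nearby ions.} Integrate \eqref{boch}, with $w_1=w_2=w_x$, over
$x$. The kernel $J$ is then multiplied pointwise by $w*w$. The Fourier
transform of the product is at most
$\hat U*|\hat w|^2\lesssim r^C\hat U$. Hence
$\int\|\mc G_{w_x}f\|_2^2\,dx\lesssim r^C$, and these ions contribute
at most $\Xi|p|_2\lesssim\Xi\ell^{-3/2}$.

\emph{Distant ions.} For $\xi=(y,q)$ with $|y|\ge r^2$, adding $\xi$
changes $h$ by $qU(\cdot-y)$, which is bounded by $\gamma$ on $B$. Let
$H_0(y)=\frac12\partial Y^j(U(\cdot-y))$. By the trapezoidal rule,
\eqref{Ub} and Lemma \ref{lL},
\begin{equation}\label{far}
D_\xi Y^j-q(H_0+H_0^+)\prec\frac{\Xi}{\sqrt n\,|y|^3},\qquad
\nabla^i\Big[H_0(y)-\frac{U(y)}{2\gamma}Y^{j+1}\Big]
\prec\frac{\Xi}{\sqrt n\,|y|^{2+i}}
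\end{equation}
for $i\le2$. Let $H=\int p(x)(1-w_x)H_x\,dx$, where $H_x$ is the
translate of $H_0$. By \eqref{ibp}, the distant ions contribute
$-\E\,\Gamma(H)$ plus an error. By \eqref{coer} and the first part of
\eqref{far}, the error is at most
\[
\Xi\,\big|p*(1+|\cdot|)^{-3}\big|_2\le\Xi\,\ell^{-3/2}\log(2\ell).
\]
Again by \eqref{coer}, $|\E\,\Gamma(H)|^2\le8n\,\E\la H,AH\ra$. By the
second part of \eqref{far} we may, with an error of the same size,
replace $H$ by $(2\gamma)^{-1}((1-w)U)*(pY^{j+1})$. As $AU=0$ away from
the origin, the Fourier transform of $(1-w)U$ is $O(r^C\beta/A)$. The
square of the remaining term is thus at most
$Cr^C\,\E\la pY^{j+1},A^{-1}pY^{j+1}\ra$.

We express this quantity through the spectral measure of $Y^{j+1}$,
using
\[
\int_{k'}|\hat p(k'-k)|^2/A(k')\lesssim\ell^{-3}\min\{\ell^2,|k|^{-2}\}.
\]
Since the total mass of that measure is at most $\Xi^2$, we arrive at
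\[
\Sigma_j(\ell)\le\Xi^2\ell^{-3}\log^2(2\ell)
+Cr^C\ell^{-3}\sum_{1\le2^i\le\ell}4^i\,\Sigma_{j+1}(2^i).
\]
Starting from $\Sigma_3\le\Xi^2$, we obtain
$\Sigma_2(\ell)\le\Xi^2\ell^{-1}$ and then the two stated bounds.
\end{proof}

\subsection*{From births to displacements}

\begin{proof}[Proof of Proposition \ref{pR}]
By \eqref{weak}, $\E[gF^r]=\E\int\mathfrak b\,D_\xi g\,d\xi$. We move
each birth to the center of the ball by writing
$D_{(u,q)}g=D_{(0,q)}g+\int_0^1u\cdot\nabla D_{(tu,q)}g\,dt$, where
$\nabla$ acts on the position of the added ion. Summing over
translations and over $r$,
\begin{equation}\label{rep}
\E\Big[g\sum_r\int F_x^r\,dx\Big]
=\E\int\big[\mathbf Y_q(x)\,D_\xi g
+\mathbf I_q(x)\cdot\nabla D_\xi g\big]\,d\xi .
\end{equation}
Here $\mathbf Y_q(x)$ is the sum over $r$ of $Y_x$, and
$\mathbf I_q(x)$ is the sum over $r$ of
$\int_0^1\int u\,\mathfrak b_{x-tu}(u,q)\,du\,dt$.

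For $r=r_0$ we use Lemmas \ref{lL} and \ref{lS}, with $\delta_2$ so
small that $r_0^C$ is absorbed by $n^{-c}$. For $r>r_0$ we interpolate
between Lemma \ref{lS} and the last claim of Lemma \ref{lL}. We find
that $\mathbf Y_q$ and $\mathbf I_q$ are $O(n^C)$ in every $L^p$ and
$O(n^{1/2-c})$ in $L^2$. Moreover the spectral measure of $\mathbf Y_q$
satisfies
\begin{equation}\label{ir}
\boldsymbol\Sigma(\ell)^{1/2}\le C_\e\,n^{1/2-c}\,\ell^{-3/2+\e}
\qquad\text{for all }\e>0 .
\end{equation}

Let $\bar Y_q$ be the spatial average of $\mathbf Y_q$, and let
$\mathbf J_q=\nabla(-\Delta)^{-1}(\mathbf Y_q-\bar Y_q)$. In a dyadic
decomposition in frequency, the piece of $\mathbf J_q$ at scale
$\ell\ge1$ is the convolution of $\mathbf Y_q$ with a kernel of $L^1$
norm $O(\ell)$. By \eqref{ir} it is $O(n^{1/2-c}\ell^{-2/5})$ in $L^2$,
and it is $O(n^C\ell)$ in $L^4$. Interpolating and summing, we get
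$\|\mathbf I_q+\mathbf J_q\|_p\lesssim n^{1/2-c}$ for some $p>2$. Since
$n/\lambda$ is tame and
$\E\int\lambda|\nabla D_\xi g|^2d\xi\lesssim\mc D(g)$,
\[
\Big|\E\int(\mathbf I_q+\mathbf J_q)\cdot\nabla D_\xi g\,d\xi\Big|
\lesssim n^{-c}L^{3/2}\,\mc D(g)^{1/2}.
\]

After an integration by parts, the only term left in \eqref{rep} is
$\E\int\bar Y_qD_\xi g\,d\xi$. By \eqref{gnz} it equals $\E[gZ]$, where
\[
Z=\sum_q\bar Y_qW_q
-\sum_j\lambda_j^{-1}D_{\xi_j}\bar Y_{q_j}(\om-\xi_j),\qquad
W_q=\sum_{j:\,q_j=q}\lambda_j^{-1}-\frac{L^3}2 .
\]
We have to show that $\|Z\|_2=o(L^{3/2})$. In the rest of the proof
constants may depend on $n$.

The variable $W_q$ is centered. By \eqref{split} with $s=L^{1/10}$,
replacing $U$ by $U_s$ in its definition changes it by
$O(L^3s^{-1/2})$ in every $L^p$. By Lemma \ref{lM}(i), the modified
variable has fluctuations $O(L^{3/2}s^3)$. Hence
$\|W_q\|_p\lesssim L^{3-1/20}$ for all $p$. By \eqref{ir} and
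interpolation, $\|\bar Y_q\|_p\lesssim L^{-3/2+1/40}$ for some $p>2$.
So the first sum in $Z$ is $o(L^{3/2})$ in $L^2$.

For the second sum, fix $r$ and let $\xi=(y,q')$ be uniform. By
\eqref{gnz} for $|x-y|\le2r^2$, and by Taylor's formula and Lemma
\ref{lL} elsewhere,
\[
\int D_\xi Y_x\,dx=q'\gamma^{-1}\big(((1-w)U)*Y^1\big)(y)+O(r^CL)
\qquad\text{in }L^2 .
\]
The bound on $\Sigma_1$ shows that the first term is also $O(r^CL)$.
Thus $\|D_\xi\bar Y_q\|_2\lesssim L^{-2+C\delta_2}$, while
$\|D_\xi\bar Y_q\|_4\lesssim1$. By H\"older's inequality and
\eqref{gnz}, the $L^2$ norm of the second sum in $Z$ is
$O(L^3\|D_\xi\bar Y_q\|_p)$ for any $p>2$. This is $O(L^{5/4})$ when
$p-2$ and $\delta_2$ are small.
\end{proof}

\subsection*{Conclusion}

\begin{proof}[Proof of Theorem \ref{tF}]
Recall that $n$ is a constant multiple of $z^{-1/2}$. We combine
\eqref{dec}, \eqref{flow}, the Schwarz inequality, Lemma \ref{lE} with
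$t=1$, and Proposition \ref{pR}. This gives
\[
L^{-3/2}\,|\E[\Pi g]|\le\big(\mc I^{1/2}+Cn^{-c}\big)\mc D(g)^{1/2}
+o(1)\|g\|_2 .
\]
By \eqref{gk},
$\limsup_L\eta_{L,\nu}\le\kappa(\mc I+Cn^{-c})$ for every $\nu>0$,
which is the upper bound.

For the lower bound, let $N_q$ be the number field of the ions of
charge $q$. Then $\zeta_qX_q=\sum_{q'}m_{qq'}N_{q'}$, with
$m_{qq'}=\zeta_q(qq'\alpha_0+q\alpha_1-q's\alpha_1)$. By the choice of
$\alpha_1$,
\[
m_{+-}=m_{-+}=-\zeta_+\zeta_-\alpha_0/\bar\zeta .
\]
The odd function
$g_0:=\frac12\sum_{q,q'}\la N_q,(-\Delta)^{-1}m_{qq'}N_{q'}\ra$
therefore satisfies
\[
\nabla_jg_0=\zeta_{q_j}v_{q_j}(x_j),\qquad
D_\xi g_0=\zeta_q(-\Delta)^{-1}X_q(x).
\]
The symbols $\hat u_q/|k|^2$ and $\hat\alpha_1/|k|^2$ are bounded and
compactly supported. By \eqref{gd}, Lemma \ref{lM}(i) and Theorem
\ref{tP}, $\E g_0^2\le C(n)L^3$. Lemma \ref{lE} with $t=-1$ gives
$\mc D(g_0)=L^3(\mc I+O(n^{-c}))$. The same lemma with $t=0$, together
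with \eqref{flow}, \eqref{dec} and Proposition \ref{pR}, gives
$\E[\Pi g_0]=L^3(\mc I+O(n^{-c})+o(1))$. Inserting $g_0$ in \eqref{gk},
\[
\liminf_{L\to\infty}\eta_{L,\nu}
\ge\kappa\big(\mc I-Cn^{-c}-\nu\,C(n)\big).
\]
We finish by letting $\nu\downarrow0$.
\end{proof}

\end{document}
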